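\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,enumerate}

\newcommand{\BA}{\mathbb{A}}\newcommand{\BC}{\mathbb{C}}\newcommand{\BQ}{\mathbb{Q}}
\newcommand{\BR}{\mathbb{R}}\newcommand{\BZ}{\mathbb{Z}}
\newcommand{\CB}{\mathcal{B}}\newcommand{\CC}{\mathcal{C}}\newcommand{\CG}{\mathcal{G}}
\newcommand{\CH}{\mathcal{H}}\newcommand{\CK}{\mathcal{K}}\newcommand{\CO}{\mathcal{O}}
\newcommand{\CP}{\mathcal{P}}\newcommand{\CS}{\mathcal{S}}\newcommand{\CT}{\mathcal{T}}
\newcommand{\CW}{\mathcal{W}}
\newcommand{\GL}{\mathrm{GL}}\newcommand{\As}{\mathrm{As}}\newcommand{\bc}{\mathrm{BC}}
\newcommand{\Tr}{\mathrm{Tr}}\newcommand{\Ind}{\mathrm{Ind}}\newcommand{\rec}{\mathrm{rec}}
\newcommand{\Gal}{\mathrm{Gal}}
\renewcommand{\Re}{\mathrm{Re}\,}\renewcommand{\Im}{\mathrm{Im}\,}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
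\newtheorem{rem}[thm]{Remark}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\numberwithin{equation}{section}

\begin{document}

\title[A converse theorem with distinguished twists]{A global converse theorem with distinguished cohomological twists}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Using Poincar\'e series on quasi-split unitary groups, we prove a global converse theorem for $\GL_n$, over totally real and CM fields, in which all the twisting representations are cuspidal, distinguished and cohomological. They can moreover be taken of one fixed weight, and unramified outside a fixed finite set. Such twists have Galois representations attached to them. We deduce that the Hasse--Weil conjecture implies the automorphy of all pure de Rham Galois representations of these fields, in any dimension and with no condition of regularity, parity or selfduality.
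\end{abstract}

\maketitle

\section{Introduction}

Let $F$ be a totally real number field, and let $E$ be either $F$ or a totally imaginary quadratic extension of $F$. For $d$ even, we say that a unitary cuspidal automorphic representation $\tau$ of $\GL_d(\BA_E)$ is \emph{distinguished} if it has a nonzero period over $\GL_d(\BA_F)$ when $[E:F]=2$, and a nonzero Shalika period when $E=F$. Its local components then have a Galois model in the first case, and a linear model in the second. We say that $\tau$ is \emph{cohomological} if its twist by some real power of $|\det|$ is regular algebraic.

Let $\Pi=\otimes_w\Pi_w$ be an irreducible admissible representation of $\GL_n(\BA_E)$. We make the two usual assumptions of converse theorems: the central character of $\Pi$ is trivial on $E^\times$, and its Satake parameters $\alpha_{w,i}$ and their inverses are bounded by a fixed power of the residual cardinality $q_w$. We add a third one, which is automatic if $\Pi$ is generic and unitary: there are infinitely many places of $F$, split in $E$, above which $q_w^{-1/2}<|\alpha_{w,i}|<q_w^{1/2}$. The complete Rankin--Selberg $L$-function $\Lambda(s,\Pi\times\tau)$ is called \emph{nice} if it extends to an entire function, bounded in vertical strips, and
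\[\Lambda(s,\Pi\times\tau)=\varepsilon(s,\Pi\times\tau)\Lambda(1-s,\Pi^\vee\times\tau^\vee).\]
Our main result is the following (see Theorem \ref{thm precise} for a finer form).

\begin{thmA}
Let $n\geq 1$, set $d=4n/[E:F]$, and let $\Pi$ be as above. Suppose that $\Lambda(s,\Pi\times\tau)$ is nice for every distinguished cohomological cuspidal representation $\tau$ of $\GL_d(\BA_E)$. Then there is an isobaric automorphic representation $\Pi'$ of $\GL_n(\BA_E)$ such that $\Pi'_w\simeq\Pi_w$ for almost all $w$.
\end{thmA}

The hypothesis holds whenever $\Pi$ is isobaric automorphic, because $d>n$. Unlike a general cusp form, a representation $\tau$ as in the theorem has a Galois representation attached to it. So when $\Pi$ comes from a Galois representation, all the $L$-functions in the hypothesis come from Galois representations too.

Fix an isomorphism $\overline{\BQ}_\ell\simeq\BC$. By the \emph{Hasse--Weil conjecture} we mean \cite[Conjecture 2.1]{Tay}. It concerns the irreducible $\ell$-adic representations of $\Gal(\overline\BQ/\BQ)$ which are almost everywhere unramified, de Rham at $\ell$ and pure. It asserts that their $L$-functions are entire, apart from the simple pole for a power of the cyclotomic character, and that the complete $L$-functions are bounded in vertical strips and satisfy the standard functional equation.

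\begin{thmB}
Assume the Hasse--Weil conjecture. Let $E$ be a totally real or CM field, and let $r:\Gal(\overline E/E)\to\GL_n(\overline\BQ_\ell)$ be irreducible, almost everywhere unramified, de Rham above $\ell$ and pure. Then there is a cuspidal automorphic representation of $\GL_n(\BA_E)$ whose Satake parameters are the Frobenius eigenvalues of $r$ at almost all places.
\end{thmB}

This covers irregular Hodge--Tate weights, and in particular Artin representations. It extends to all dimensions the link that Weil \cite{Wei} found between the Hasse--Weil conjecture and the modularity of elliptic curves.

Theorem A has a local and a global background. Locally, twisting only by distinguished representations is the theme of the relative converse theorem. This was proved by Hakim \cite{Hak} for $\GL_2$, by Ok \cite{Ok} for cuspidal representations in the Galois case, and by Matringe \cite{Mat} for square integrable representations and both models. These results say that gamma factors against distinguished twists detect distinction. The paper \cite{Mat} led us to ask what the same twists detect over a number field, and Theorem A says that they detect automorphy. No selfduality is required of $\Pi$.

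Globally, the converse theorems of Cogdell and Piatetski-Shapiro \cite{CPS1,CPS2} use cuspidal twists of every rank up to $n-1$ or $n-2$. Their variants restrict the ramification of the twists at finite places, or allow some poles \cite{BK}. For $n\geq4$ they all involve twists which have no selfduality and have arbitrary Archimedean components, such as Maass forms. The conjectures on $L$-functions of Galois representations say nothing directly about these twists. We know of no earlier converse theorem for general $n$ which uses only selfdual twists, or only algebraic ones.

Here is the idea of the proof, for $[E:F]=2$. As in \cite{CPS1}, we take a Whittaker function $\CW$ having the Hecke eigenvalues of $\Pi$, and we form
\[\Theta(x,g)=\sum_{a\in N_n(E)\backslash\GL_n(E),\ (0,\dots,0,1)a=x}\CW(ag),\qquad x\in E^n.\]
The classical argument shows that $\Theta(x,g)$ does not depend on $x\neq0$. We prove less, namely that it is a \emph{continuous} function of $x\in E_S^n$, where $S$ is the set of bad places. This is enough, since integrating over $x$ then produces a Hecke eigenfunction on $\GL_n(E)\backslash\GL_n(\BA_E)$. To get the continuity, we make $\Theta(x,g)$ the main term of a cuspidal Poincar\'e series on $\mathrm U(n,n)$, whose spectral expansion involves exactly the $L$-functions of our hypothesis. Their functional equations turn it into a second Poincar\'e series, which we arrange to be supported on the open Bruhat cell. There the vector $x$ enters only through quadratic exponentials of the Weil representation, and these are continuous.

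The test functions come from the Zeta integrals of Shimura type of Gelbart and Piatetski-Shapiro \cite{GPS}, studied for unitary groups in \cite{Wat,BAS,Mor}. The use of Poincar\'e series to prescribe local components is classical (see \cite{PSP}). Proving a converse theorem by averaging Rankin--Selberg $L$-functions over a family goes back to Venkatesh's work on $\GL_2$ \cite{Ven} (see also \cite{BFL}), where the hypothesis bears on additive twists. The case $E=F$ is deduced from the other one by a patching argument of the kind used in \cite{Ram}.

Section \ref{sec prel} describes the unitary group and the family of twists. Section \ref{sec local} contains the local theory. In Section \ref{sec Poincare} we construct the Poincar\'e series and prove its functional equation. The continuity of $\Theta$, which is the central step, is established in Section \ref{sec cont}. Theorems A and B are proved in Section \ref{sec conv}.

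We point out two limitations. We make no claim about the components of $\Pi'$ at the bad places. We also treat only totally real and CM fields, because the unitary group must have discrete series at all Archimedean places.

\section{Preliminaries}\label{sec prel}

\subsection{Notation}
Until Section \ref{sec main} we assume that $[E:F]=2$, and we write $x\mapsto\bar x$ for the conjugation. The letters $v$ and $w$ denote places of $F$ and $E$ respectively. We put $\BA=\BA_F$ and $E_v=E\otimes_FF_v$. For finite $v$, we let $\CO_v$ be the ring of integers of $E_v$, $\varpi_v$ a uniformizer of $F_v$, and $q_v$ the residual cardinality of $F_v$. The absolute values $|\ |_w$ are normalized so that the product formula holds, and $|\ |$ is their product, on $E_v^\times$ or on $\BA_E^\times$. For a matrix $x$, we let $|x|_w$ be the largest absolute value of its entries. A subscript $S$ refers to the places in or above $S$, and a superscript $S$ to the other places.

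We fix the standard additive character $\psi$ of $F\backslash\BA$, and put $\psi_E=\psi\circ\Tr_{E/F}$. We also write $\psi_E$ for the character $z\mapsto\psi_E(\sum z_{i,i+1})$ of the upper unipotent subgroup $N_n$ of $\GL_n$. We fix a unitary character $\mu$ of $E^\times\backslash\BA_E^\times$ extending the quadratic character $\eta_{E/F}$. Vectors are rows, $e=(0,\dots,0,1)$, and $\langle x,y\rangle=\Tr_{E/F}(x\,{}^t\bar y)$.

Finally we fix a finite set $S$ of places of $F$. It contains the Archimedean and dyadic places, those where $E/F$, $\psi$ or $\mu$ ramifies, and a finite split place $v_0$. We fix two distinct split places $v_1,v_2\notin S$, and put $T=S\cup\{v_1,v_2\}$.

\subsection{The unitary group and its norms}
Let $G$ be the $F$-group of all $g\in\GL_{2n}(E)$ such that $gJ\,{}^t\bar g=J$. Here, for $a\in\GL_n(E)$ and $b$ Hermitian, we write
\[J=\begin{pmatrix}&I_n\\-I_n&\end{pmatrix},\quad m(a)=\begin{pmatrix}a&\\&{}^t\bar a^{-1}\end{pmatrix},\quad u(b)=\begin{pmatrix}I_n&b\\&I_n\end{pmatrix},\quad u^-(b)=\begin{pmatrix}I_n&\\b&I_n\end{pmatrix}.\]
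Let $U$ be the group of all $u(b)$, and put $P=m(\GL_n)U$ and $N=m(N_n)U$. The formula
\[\psi_N(m(z)u(b))=\psi_E(z)\psi(b_{nn})\]
defines a nondegenerate character of $N(F)\backslash N(\BA)$. For representations of $G$, generic means $\psi_N^{-1}$-generic. We write $G_v=G(F_v)$, and similarly for subgroups. For $v\notin S$ we put $K_v=G_v\cap\GL_{2n}(\CO_v)$.

Let $p(g)$ be the vector of the $n\times n$ minors of the last $n$ rows of $g$. For $g\in G_v$ we put
\[\|g\|_v=\prod_{w|v}\max(1,|g|_w,|g^{-1}|_w),\qquad\nu_v(g)=\inf_{u\in N_v}\|ug\|_v,\qquad\Delta_v(g)=\prod_{w|v}|p(g)|_w^{-1}.\]
The last two functions are left $N_v$-invariant, and $\Delta_v^{-1}\ll\nu_v^n$. If $v\notin S$ and $g\in N_vm(t)K_v$ with $t$ diagonal, then $\nu_v(g)=\|m(t)\|_v$ and $\Delta_v(g)=|\det t|$. We denote by $\|\ \|$, $\nu$ and $\Delta$ the products over all $v$, and we set
\[\rho(g)=\nu_S(g)\Delta(g)^{-1}.\]
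For $g,g'\in G(\BA)$ we have
\begin{equation}\label{eq translate}
\nu(gg')\gg\nu(g)\|g'\|^{-1},\qquad\rho(gg')\gg\rho(g)\|g'\|^{-n-1}.
\end{equation}

For $\gamma\in G(F)$, the number $\Delta(\gamma)^{-1}$ is the height of the projective point $p(\gamma)$. Hence it depends only on $P(F)\gamma$, and $\rho(\gamma)\geq\nu_S(\gamma)\geq1$. Looking at the minors, we get
\begin{equation}\label{eq height b}
\Delta(\gamma)^{-1}\geq\prod_w\max(1,|b|_w)\quad\text{if }\gamma\in P(F)Ju(b)\text{ or }\gamma\in P(F)u^-(b).
\end{equation}

The number of $E$-points of bounded height in an affine space grows polynomially. Moreover, as $N(F)\backslash N(\BA)$ is compact, each coset $N(F)\gamma$ contains an element of norm $\ll\nu(\gamma)$. So we can fix $B\geq1$, depending only on $E$ and $n$, such that
\begin{equation}\label{eq B}
\sum_{\gamma\in N(F)\backslash G(F)}\nu(\gamma)^{-B}<\infty,\qquad\sum_{y\in E^n}\prod_w\max(1,|y|_w)^{-B}<\infty.
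\end{equation}

\subsection{The family of twists}\label{sec family}
For each Archimedean $v$ we fix a generic discrete series representation $\pi_v^0$ of $G_v=\mathrm U(n,n)$. By \cite{Kos,Vog}, its infinitesimal character can be any $(a_1>\dots>a_{2n})\in(\frac12+\BZ)^{2n}$. We call it \emph{$\kappa$-regular} if $a_i-a_{i+1}\geq\kappa$ for all $i$. For each finite $v\in S$ we fix a Bernstein component $\mathfrak s_v$ of $G_v$ containing a generic representation, and we require $\mathfrak s_{v_0}$ to be supercuspidal.

Let $\CC$ be the set of globally generic cuspidal representations $\pi$ of $G(\BA)$ which are unramified outside $T$, with $\pi_v\simeq\pi_v^0$ for $v|\infty$, and with $\pi_v\in\mathfrak s_v$ for finite $v\in S$. There is no condition at $v_1$ and $v_2$.

By \cite{KK,CPSS}, each $\pi\in\CC$ has a stable base change $\bc(\pi)$, an isobaric representation of $\GL_{2n}(\BA_E)$. At Archimedean and at unramified places it is given by restriction of parameters. At a split place it is $\pi_v\otimes\pi_v^\vee$. At every place it preserves the gamma factors of twists by general linear groups. We put
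\[\tau=\tau(\pi)=\bc(\pi)\otimes\mu.\]

\begin{prop}\label{prop family}
For $\pi\in\CC$, the representation $\tau$ is cuspidal, cohomological, distinguished, and tempered at all finite places. Its Archimedean components do not depend on $\pi$.
\end{prop}
\begin{proof}
The isobaric representation $\bc(\pi)$ is supercuspidal above $v_0$, hence cuspidal. Its Archimedean parameters are $\bigoplus_i(z/\bar z)^{a_i}$, so $\bc(\pi)$ and $\tau\otimes|\det|^{1/2}$ are regular algebraic. By \cite[Theorem 11.2]{GRS}, the partial Asai $L$-function of $\tau$ has a pole at $s=1$. Hence $\tau$ is distinguished by \cite{Fli,FZ}. Temperedness is \cite[Corollary VII.1.11]{HT}.
\end{proof}

\subsection{Test functions at the places in $S$}

\begin{lem}\label{lm xi}
For each $A>0$ there is $\kappa=\kappa(A,n)$ with the following property. If the $\pi_v^0$ are $\kappa$-regular, there is a smooth function $\xi=\otimes_{v\in S}\xi_v$ on $G_S$ such that:
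\begin{enumerate}[(i)]
\item $\xi(ug)=\psi_N(u)\xi(g)$ for $u\in N_S$, and $\xi$ is nonzero on $m(\GL_n(E_S))$;
\item $\xi$ and all its right derivatives are $O(\nu_S^{-A})$;
\item for $v|\infty$, the function $\xi_v$ generates the Harish-Chandra module of $(\pi_v^0)^\vee$, and for finite $v$ it generates a representation in the component $\mathfrak s_v^\vee$.
\end{enumerate}
\end{lem}
\begin{proof}
For finite $v$, the $\mathfrak s_v^\vee$-component of $C_c^\infty(N_v\backslash G_v,\psi_N)$ is nonzero, because this space pairs nontrivially with the Whittaker model of any generic representation. We take $\xi_v$ in this component, with $\xi_v(1)\neq0$.

Let $v|\infty$. Choose a vector of $\pi_v^0$, finite under a maximal compact subgroup, whose Whittaker function $W$ satisfies $W(1)\neq0$. Let $c$ be its diagonal matrix coefficient, and put
\[\xi_v(g)=\int_{N_v}\overline{c(ug)}\,\psi_N(u)^{-1}du.\]
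Given $A'$, the function $c$ and its left and right derivatives are $O(\|g\|_v^{-A-A'})$ if $\kappa$ is large enough, by \cite{TV}. For $t$ diagonal we have $\|m(t)\|_v\leq\|um(t)\|_v$, so $\|u\|_v\ll\|um(t)\|_v^2$. With $A'$ large in terms of $n$, this gives the convergence of the integral and (ii).

The function $W$ lies in the Whittaker Harish-Chandra Schwartz space (\cite[\S15.3]{Wal}, \cite{vdB}), so it is bounded. As $c$ and its derivatives are integrable, we can apply the Whittaker functional to Schur's orthogonality relation. This shows that $\int_{N_v\backslash G_v}\xi_vW=\int_{G_v}\bar c\,W$ is a nonzero multiple of $W(1)$. Thus $\xi_v\neq0$. By the Iwasawa decomposition, a translate of $\xi_v$ under the maximal compact subgroup is nonzero on $m(\GL_n(E_v))$.
\end{proof}

\section{Local Zeta integrals of Shimura type}\label{sec local}

From now on we fix a family $\Pi=(\Pi_w)$ of irreducible unramified representations of the groups $\GL_n(E_w)$, for $w$ not above $S$. We assume the following.
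\begin{enumerate}
\item[(E1)] There is $\theta\geq0$ such that $q_w^{-\theta}\leq|\alpha_{w,i}|\leq q_w^\theta$ for all $w$ and $i$.
\item[(E2)] There is a character $\chi$ of $E^\times\backslash\BA_E^\times$ such that each $\Pi_w$ has central character $\chi_w$.
\item[(E3)] For $w$ above $v_1$ or $v_2$, we have $q_w^{-1/2}<|\alpha_{w,i}|<q_w^{1/2}$.
\end{enumerate}
We put $\Pi_v=\otimes_{w|v}\Pi_w$. The conjugate $\Pi^*$ of the contragredient of $\Pi$ satisfies the same conditions. As $\tau$ is conjugate selfdual, we have $L(s,\Pi_v^*\times\tau_v)=L(s,\Pi_v^\vee\times\tau_v^\vee)$.

\subsection{The integrals}
For $v\notin S$, the Weil representation $\omega_v$ of $G_v$ acts unitarily on $C_c^\infty(E_v^n)$ by
\[\omega_v(m(a))\phi(x)=\mu(\det a)|\det a|^{1/2}\phi(xa),\qquad\omega_v(u(b))\phi(x)=\psi(xb\,{}^t\bar x)\phi(x),\]
\[\omega_v(J)\phi(x)=\widehat\phi(x):=\int_{E_v^n}\phi(y)\psi(\langle x,y\rangle)dy.\]
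For $r\geq0$, let $\CS_{v,r}$ be the space of functions supported in $\varpi_v^{-r}\CO_v^n$ and invariant under $\varpi_v^r\CO_v^n$. It is stable under $K_v$, which is generated by $J$ and $K_v\cap P_v$. The characteristic function $\phi^0$ of $\CO_v^n$ is fixed by $K_v$.

Let $W_{\Pi_v}$ be the normalized spherical $\psi_E$-Whittaker function with the Satake parameters of $\Pi_v$. We put
\[f_s^0(u(b)m(a)k)=|\det a|^{s+\frac{n-1}2}W_{\Pi_v}(a),\qquad k\in K_v.\]
For $\pi\in\CC$, for $W$ in the Whittaker model of $\pi_v$, and for $f$ transforming on the left under $N_v$ as $f_s^0$ does, we put
\[Z(W,f,\phi)=\int_{N_v\backslash G_v}W(g)f(g)\,\omega_v(g)\phi(e)\,dg.\]

If $v\notin T$ and $W^0$ is the normalized spherical vector, then for $\Re s>\theta$ we have (\cite{Wat,BAS})
\begin{equation}\label{eq unr}
Z(W^0,f_s^0,\phi^0)=L(s,\Pi_v\times\tau_v)\,L(2s,\Pi_v,\As)^{-1}.
\end{equation}
The normalizations can be checked with the Casselman--Shalika formula. It reduces \eqref{eq unr}, at inert and at split places respectively, to the following Cauchy--Littlewood identities for the characters of $\mathrm{SO}_{2n+1}$ and of $\GL_{2n}$:
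\[\sum_\lambda\mathrm{so}_\lambda(t)s_\lambda(x)=\frac{\prod_i(1+x_i)\prod_{i<j}(1-x_ix_j)}{\prod_{i,k}(1-x_it_k)(1-x_it_k^{-1})},\]
\[\sum_{\lambda,\lambda'}s_{[\lambda,\lambda']}(t)s_\lambda(x)s_{\lambda'}(y)=\frac{\prod_{i,j}(1-x_iy_j)}{\prod_{i,k}(1-x_it_k)(1-y_it_k^{-1})}.\]
Here $x_i=\alpha_{w,i}\mu_w(\varpi_v)q_w^{-s}$, and $y_i$ is the same expression at $\bar w$.

\subsection{The local functional equation}
Let $v\in\{v_1,v_2\}$. By (E3), the representation $\Pi_v$ is an irreducible principal series, hence generic. Let $I(\Pi_v,s)$ be the space of right smooth functions $f$ on $U_v\backslash G_v$ such that, for all $g$, the function
\[a\mapsto|\det a|^{-s-\frac{n-1}2}f(m(a)g)\]
belongs to the $\psi_E$-Whittaker model of $\Pi_v$. This is the representation induced from $\Pi_v|\det|^{s-1/2}$. A \emph{polynomial section} is a finite sum $f_s=\Delta_v^s\sum_kq_v^{ks}h_k$ with $h_k\in I(\Pi_v,0)$. For such a section, $Z(W,f_s,\phi)$ is a rational function of $q_v^{-s}$ by \cite{BAS}.

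\begin{thm}[{\cite[Theorem 3.1 and Corollary 1.1]{Mor}}]\label{thm Mor}
There is an operator $\mathcal M(s):I(\Pi_v,s)\to I(\Pi_v^*,1-s)$, equal to the standard intertwining operator times a nonzero rational function of $q_v^{-s}$ which does not depend on $\pi_v$, such that
\[Z(W,\mathcal M(s)f_s,\phi)=\omega_{\pi_v}(-1)^n\,\gamma(s,\Pi_v\times\tau_v,\psi_E)\,Z(W,f_s,\phi).\]
Here $\omega_{\pi_v}$ is the central character, and the gamma factor is the product over $w|v$ of those of \cite{JPSS}.
\end{thm}

We need this result only at a split place, and only for the Weil representation attached to the trivial character. Indeed $\omega_v$ is the twist of the latter by $\mu_w\circ\det$, and this twist can be moved to $\pi_v$.

We call $(f,f^*)$ a \emph{dual pair} if $f_s$ and $f_s^*$ are polynomial sections of $I(\Pi_v,s)$ and $I(\Pi_v^*,s)$ such that $f_{1-s}^*=\mathcal M(s)f_s$.

\begin{cor}\label{cor entire}
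For a dual pair, both sides of the identity
\[\frac{Z(W,f_{1-s}^*,\phi)}{L(1-s,\Pi_v^\vee\times\tau_v^\vee)}=\omega_{\pi_v}(-1)^n\varepsilon(s,\Pi_v\times\tau_v,\psi_E)\frac{Z(W,f_s,\phi)}{L(s,\Pi_v\times\tau_v)}\]
belong to $\BC[q_v^{\pm s}]$.
\end{cor}
\begin{proof}
Write $g=m(t)k$ with $t$ diagonal. On the support of the integrand, the ratios $t_i/t_{i+1}$ and the entry $t_n$ are bounded, so all the $t_i$ are bounded. In this region we use the asymptotics of Whittaker functions, the temperedness of $\pi_v$, and (E3). They show that the integrand times the inverse modulus character is $O(|\det t|^{\Re s-\theta_v})$ for some $\theta_v<1/2$. Hence the right hand side is holomorphic for $\Re s>\theta_v$. For the same reason the left hand side is holomorphic for $\Re s<1-\theta_v$. These two half planes cover $\BC$.
\end{proof}

\subsection{Two dual pairs}

\begin{lem}\label{lm pairs}
There are nonzero $p_i\in\BC[q_{v_i}^{\pm s}]$ and dual pairs $(f_i,f_i^*)$ at $v_i$, for $i=1,2$, such that:
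\begin{enumerate}[(i)]
\item $f_{1,s}^*$ is supported in $\{pJu(b):p\in P_{v_1},\ b\text{ integral}\}$, and $f_{1,s}(m(a))=p_1(s)f_s^0(m(a))$ for all $a$;
\item $f_{2,s}$ is $p_2(s)f_s^0$ times the characteristic function of $\{pu^-(b):p\in P_{v_2},\ b\text{ integral}\}$.
\end{enumerate}
\end{lem}
\begin{proof}
Both sets are open and compact modulo $P$, so cutting off a spherical section to either of them gives a polynomial section. For (ii), we apply $\mathcal M(s)$ to the cut off section and clear denominators.

For (i), we apply $\mathcal M(s)^{-1}$ to the cut off spherical section for $\Pi_{v_1}^*$. This operator is a nonzero rational multiple of the standard intertwining operator in the other direction. For the latter, the value at the identity of the image of our section, seen as a vector of $\Pi_{v_1}$, is an integral over $Ju(b)$ with $b$ integral. The integrand is the spherical vector, so this value is a nonzero spherical vector. We then clear denominators.
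\end{proof}

We shall shrink the support of $f_2$. Put $z=m(\varpi_{v_2}I_n)$ and $c(s)=\chi_{v_2}(\varpi_{v_2})q_{v_2}^{-2n(s+\frac{n-1}2)}$. For $j\geq0$ we define
\[f_{2,s}^{(j)}(g)=c(s)^jf_{2,s}(gz^{-j}),\qquad f_{2,s}^{*(j)}(g)=c(1-s)^jf_{2,s}^*(gz^{-j}).\]
This is again a dual pair. Since $z^ju^-(b)z^{-j}=u^-(\varpi_{v_2}^{-2j}b)$, we have
\begin{equation}\label{eq f2}
f_{2,s}^{(j)}=p_2(s)f_s^0\cdot\mathbf 1_{\{pu^-(b)\,:\,p\in P_{v_2},\ b\equiv0\bmod\varpi_{v_2}^{2j}\}}.
\end{equation}

\subsection{A majorization}
By (E1) and the Casselman--Shalika formula, there is $\theta'\geq\theta$, depending only on $n$ and $\theta$, such that $|f_0^0|\leq\nu_v^{\theta'}$ for all $v\notin S$. At $v_1$ and $v_2$, the Whittaker model of $\Pi_v$ is spanned by the translates of $W_{\Pi_v}$, so every element of $I(\Pi_v,0)$ is $O(\nu_v^{\theta'})$. The same holds for $\Pi^*$. We put
\[\sigma_0=2(\theta'+B).\]

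\begin{lem}\label{lm maj}
There is $C_0=C_0(E,n,\theta)$ with the following property. Let $v\notin S$, let $k,r\geq0$, and let $\phi\in\CS_{v,r}$. Let $h$ be a function on $G_v$ which transforms on the left under $N_v$ as $f_0^0$ does, is right invariant under the principal congruence subgroup of $K_v$ of level $\varpi_v^k$, and satisfies $|h|\leq\nu_v^{\theta'}$. Then
\[\Delta_v(g)^{\sigma_0}\,|h(g)\,\omega_v(g)\phi(e)|\leq q_v^{C_0(k+r)}\|\phi\|_\infty\,\nu_v(g)^{-B}.\]
\end{lem}
\begin{proof}
We may assume that $g=m(t)k'$ with $t$ diagonal and $k'\in K_v$, and that the left hand side is nonzero. The two invariance properties of $h$ force $t_i/t_{i+1}\in\varpi_v^{-k}\CO_v$. As $\omega_v(k')\phi\in\CS_{v,r}$, we also have $t_n\in\varpi_v^{-r}\CO_v$. So $t'=\varpi_v^lt$ is integral for $l=nk+r$. Since $\|m(t')\|_v\leq|\det t'|^{-2}$, we get
\[\Delta_v(g)\leq q_v^{2nl},\qquad\Delta_v(g)^2\leq q_v^{(4n+2)l}\nu_v(g)^{-1}.\]
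Unitarity gives $\|\omega_v(k')\phi\|_\infty\leq q_v^{2nr}\|\phi\|_\infty$. So the left hand side is at most $q_v^{2nr}\|\phi\|_\infty\Delta_v(g)^{\sigma_0+1/2}\nu_v(g)^{\theta'}$, and the claim follows.
\end{proof}

\section{A Poincar\'e series and its functional equation}\label{sec Poincare}

We fix $A>B+(n+1)\sigma_0$, to be specified in Section \ref{sec cont}. We assume that the $\pi_v^0$ are $\kappa(A,n)$-regular, and we take $\xi$ as in Lemma \ref{lm xi}. The variable data are two integers $r,j\geq0$ and a function $\phi\in\CS_{v_1,r}$. We put
\[R=q_{v_1}^r,\qquad M=q_{v_2}^j.\]
We take $(f_{v,s},\phi_v)$ to be $(f_{1,s},\phi)$ at $v_1$, $(f_{2,s}^{(j)},\phi^0)$ at $v_2$, and $(f_s^0,\phi^0)$ outside $T$. For $g\in G(\BA)$ we define
\[\CB_s(g,\phi)=\xi(g_S)\prod_{v\notin S}f_{v,s}(g_v)\,\omega_v(g_v)\phi_v(e),\qquad\CP_s(g,\phi)=\sum_{\gamma\in N(F)\backslash G(F)}\CB_s(\gamma g,\phi).\]
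The terms of the series are well defined, since $\CB_s$ transforms on the left by $\psi_N$. We define $\CB_s^*$ and $\CP_s^*$ in the same way, using $f_{1,s}^*$, $f_{2,s}^{*(j)}$ and the spherical sections for $\Pi^*$, with the same $\xi$ and the same $\phi_v$.

\begin{prop}\label{prop bound}
There is $C_1=C_1(E,n,\theta)\geq1$ such that, for $\sigma=\Re s$ in the interval $[\sigma_0,(A-B)/(n+1)]$, we have
\begin{align*}
|\CB_s(g,\phi)|&\ll\|\phi\|_\infty R^{C_1}\,\nu(g)^{-B}\rho(g)^{\sigma_0-\sigma},\\
|\CB_s^*(g,\phi)|&\ll\|\phi\|_\infty R^{C_1}M^{C_1\sigma}\,\nu(g)^{-B}\rho(g)^{\sigma_0-\sigma}.
\end{align*}
The implied constants do not depend on $g$, $\phi$, $r$, $j$ or $\Im s$.
\end{prop}

It is essential for us that the exponent of $R$ does not depend on $\sigma$.

\begin{proof}
We apply Lemma \ref{lm maj} at each $v\notin S$. Outside $T$, the local factor is at most $\Delta_v^{\sigma-\sigma_0}\nu_v^{-B}$. At $v_1$ we get the same bound times $O(\|\phi\|_\infty R^{C_0})$. At $v_2$, for $\CB_s$, we get the same bound times $O(1)$, by \eqref{eq f2}.

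It remains to treat $\CB_s^*$ at $v_2$. If $h\in I(\Pi_{v_2}^*,0)$ is fixed, then $g\mapsto h(gz^{-j})$ has level $2j+O(1)$ and is $O(M^{2\theta'}\nu_{v_2}^{\theta'})$. Moreover $\Delta_{v_2}(gz^{-j})\leq M^{2n}\Delta_{v_2}(g)$, and $|c(1-s)|^j\leq M^{2n\sigma}$. As $\sigma\geq1$, the loss is $O(M^{C_1\sigma})$ for a suitable $C_1$.

Finally $\Delta^S\ll\Delta\,\nu_S^n=\rho^{-1}\nu_S^{n+1}$. Hence $|\xi|(\Delta^S)^{\sigma-\sigma_0}\ll\nu_S^{-B}\rho^{\sigma_0-\sigma}$, by the condition on $\sigma$.
\end{proof}

By \eqref{eq translate} and \eqref{eq B}, for $s$ in this strip the two series converge absolutely and locally uniformly, and the sums of the absolute values have moderate growth. The same is true after differentiation.

We now introduce the analytic hypothesis, which stays in force until Section \ref{sec main}.
\begin{enumerate}
\item[(H)] There is a meromorphic function $\gamma_S$, of at most exponential growth on every vertical line avoiding its poles, such that the following holds for all $\pi\in\CC$. The function $L^S(s,\Pi\times\tau)$ extends to an entire function, of at most exponential growth in vertical strips, and
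\[L^S(s,\Pi\times\tau)=\gamma_S(s)\,L^S(1-s,\Pi^\vee\times\tau^\vee)\prod_{i=1}^2\varepsilon(s,\Pi_{v_i}\times\tau_{v_i},\psi_E).\]
\end{enumerate}
The factor $\gamma_S$ is not prescribed. We only ask that it does not depend on $\pi$.

The Euler products $L^T(2s,\Pi,\As)^{\pm1}$ and $L^T(2s,\Pi^*,\As)^{\pm1}$ are bounded for $\Re s\geq\sigma_0$. For fixed $g$, $\phi$ and $j$ we put
\[\CK(s)=L^T(2s,\Pi,\As)\CP_s(g,\phi),\qquad\CK^*(s)=L^T(2s,\Pi^*,\As)\CP_s^*(g,\phi).\]

\begin{prop}\label{prop FE}
The function $\CK$ extends to an entire function, of at most exponential growth in vertical strips. For $s$ in the strip of Proposition \ref{prop bound}, we have $\CK(1-s)=\pm\gamma_S(1-s)\CK^*(s)$.
\end{prop}
\begin{proof}
By Lemma \ref{lm xi} and the moderate growth, $\CP_s$ and $\CP_s^*$ are automorphic forms. Their level, infinitesimal character and Archimedean types are bounded independently of $s$. Under $G_{v_0}$ they generate representations whose proper Jacquet modules vanish, so they are cusp forms. They therefore lie in a fixed finite dimensional space of cusp forms. We choose for it an orthonormal basis $(\overline{\varphi_k})$, where each $\varphi_k$ is a factorizable vector, spherical outside $T$, in an irreducible cuspidal representation $\pi_k$. By Lemma \ref{lm xi}(iii), we may assume that $\pi_k$ has the local components prescribed in Section \ref{sec family}.

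As $\varphi_k$ is rapidly decreasing, we can unfold:
\[\int_{G(F)\backslash G(\BA)}\CP_s\,\varphi_k=\int_{N(\BA)\backslash G(\BA)}\CB_s\,W_k,\]
where $W_k$ is the $\psi_N^{-1}$-Whittaker function of $\varphi_k$. It vanishes unless $\pi_k\in\CC$, and in that case it is factorizable. By \eqref{eq unr} we obtain
\[\CK(s)=\sum_{k:\ \pi_k\in\CC}c_k\,L^S(s,\Pi\times\tau_k)\prod_{v\in\{v_1,v_2\}}\frac{Z(W_{k,v},f_{v,s},\phi_v)}{L(s,\Pi_v\times\tau_{k,v})},\]
where $c_k=\overline{\varphi_k(g)}\int_{N_S\backslash G_S}\xi\,W_{k,S}$. The analogous formula holds for $\CK^*$, with the same $c_k$.

The proposition now follows from (H) and Corollary \ref{cor entire}, provided that the sign $\prod_i\omega_{\pi_{k,v_i}}(-1)^n$ does not depend on $k$. The central character of $\pi_k$ is automorphic and unramified outside $T$, so this sign equals $\prod_{v\in S}\omega_{\pi_{k,v}}(-1)^n$. The latter is determined by the $\pi_v^0$ and the $\mathfrak s_v$.
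\end{proof}

\section{Continuity of the mirabolic series}\label{sec cont}

\subsection{The mirabolic series}
We first fix the constants. Put
\[\delta=\frac1{4C_1},\qquad C_2=C_1+\frac{B+\sigma_0}2.\]
Choose $\sigma_1\geq4\sigma_0$ so large that
\begin{equation}\label{eq sigma1}
C_2-\sigma_1/16\leq-2n-1,\qquad C_1-\delta(\sigma_1/4-\sigma_0)\leq-2n-1,
\end{equation}
and take $A=B+(n+1)(\sigma_1+1)$. These numbers, and hence $\kappa=\kappa(A,n)$, depend only on $E$, $n$ and $\theta$.

Next we choose $\sigma\in[\sigma_1,\sigma_1+1]$ such that $\gamma_S$ has no pole on the line $\Re s=1-\sigma$. We then choose a real number $s_0\in[\sigma/4,\sigma/2]$ such that $p_0:=p_1(s_0)p_2(s_0)\neq0$. We put $\lambda=\mu|\ |^{s_0+n/2}$, a character of $E^\times\backslash\BA_E^\times$.

For $g\in\GL_n(\BA_E)$ and $x\in E^n$ we define
\[\CW(g)=\lambda_S(\det g_S)^{-1}\xi(m(g_S))\prod_{v\notin S}W_{\Pi_v}(g_v),\qquad\Theta(x,g)=\sum_{\substack{a\in N_n(E)\backslash\GL_n(E)\\ea=x}}\CW(ag).\]
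For $\gamma\in\GL_n(E)$, and for an idele $t$ with trivial components above $S$, we have
\begin{equation}\label{eq Theta}
\Theta(x,\gamma g)=\Theta(x\gamma,g),\qquad\Theta(x,tg)=\chi(t)\Theta(x,g).
\end{equation}
These identities hold term by term. To check convergence we may therefore assume that $xg$ is integral outside $S$. In this case $\lambda(\det g)\Theta(x,g)$ is a subseries of the Poincar\'e series at $m(g)$ formed with spherical data at all $v\notin S$, to which the proof of Proposition \ref{prop bound} applies. Hence $\Theta(x,g)$ converges absolutely and is continuous in $g$.

As a function of $g$, it is right invariant under a compact open subgroup of the finite adelic group, which is maximal outside $S$. It is an eigenfunction of the spherical Hecke algebras outside $S$, with the eigenvalues of $\Pi$. Finally $\Theta(e,\cdot)\neq0$, because its $\psi_E$-Fourier coefficient along $N_n$ is $\CW$ (see \cite[\S6]{CPS1}), and $\CW\neq0$ by Lemma \ref{lm xi}(i).

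\subsection{The estimate on minor balls}
Let $X$ be the restricted product of the $E_v^n$ for $v\neq v_1$. Put $Y=E_{v_1}^n$, and $Y_r=\varpi_{v_1}^r\CO_{v_1}^n$ for $r\in\BZ$. For $y\in E^n$ we put
\[H(y)=\prod_{w\nmid v_1}\max(1,|y|_w).\]
The product formula gives
\begin{equation}\label{eq sep}
H(y)H(y')\geq2^{-[E:\BQ]}R^2\quad\text{if }y\neq y'\text{ and }y-y'\in Y_r.
\end{equation}
A coset of $Y_r$ in $Y$, with $r\geq0$, is called a \emph{ball of level $r$}. By analogy with the circle method, we call it \emph{major} if it contains some $y\in E^n$ with $H(y)\leq R^{1/2}$, and \emph{minor} otherwise.

Let $\Phi_S\in C_c^\infty(E_S^n)$, and let $\Phi$ be the function on $X$ obtained by tensoring $\Phi_S$ with $\phi^0$ at all other places. Let $g\in\GL_n(\BA_E)$ have trivial components at $v_1$ and $v_2$. We define a distribution on $Y$ by the finite sum
\[\CT_g(\beta)=\sum_{x\in E^n}\Theta(x,g)\Phi(xg)\widehat\beta(x),\qquad\beta\in C_c^\infty(Y).\]
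We write $\CT_g(D)$ for $\CT_g(\mathbf 1_D)$.

\begin{prop}\label{prop minor}
Fix $\Phi_S$, the finite part of $g$, and $r_0\geq0$. There is $C>0$ such that, for all $g_\infty$, all $r\geq0$ and all minor balls $D\subset Y_{-r_0}$ of level $r$, we have
\[|\CT_g(D)|\leq C\|m(g_\infty)\|^CR^{-2n-1}.\]
\end{prop}
\begin{proof}
In this proof the implied constants may depend on the fixed data, and polynomially on $\|m(g_\infty)\|$. They do not depend on $r$, $D$, $\Im s$, or the variables of summation. Thanks to \eqref{eq translate}, we may replace $\nu(\gamma m(g))$ and $\rho(\gamma m(g))$ by $\nu(\gamma)$ and $\rho(\gamma)$ when we use Proposition \ref{prop bound}.

Let $j$ be the largest integer such that $M\leq R^\delta$, so that $M\gg R^\delta$. We put
\[c_x=\Phi(xg)\widehat{\mathbf 1_D}(x),\qquad\phi=\sum_{x\in E^n}c_x\mathbf 1_{x+Y_r}.\]
We have $|\widehat{\mathbf 1_D}|=R^{-2n}\mathbf 1_{Y_{-r}}$. Each of the $R^{2n}$ cosets of $Y_0$ in $Y_{-r}$ contains $O(1)$ points $x\in E^n$ with $\Phi(xg)\neq0$. Hence $\phi\in\CS_{v_1,r}$ and $\|\phi\|_\infty\leq\sum_x|c_x|\ll1$.

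\medskip
\emph{Step 1: the main term.} We claim that
\begin{equation}\label{eq step1}
\CP_{s_0}(m(g),\phi)=p_0\,\lambda(\det g)\,\CT_g(D)+O(R^{C_1}M^{\sigma_0-s_0}).
\end{equation}
Take $x$ with $c_x\neq0$, and consider the nonzero terms of $\CP_{s_0}(m(g),\mathbf 1_{x+Y_r})$. By \eqref{eq f2}, they are indexed by elements $\gamma=m(a)u^-(b)$, with $a\in N_n(E)\backslash\GL_n(E)$ and with $b$ rational and divisible by $\varpi_{v_2}^{2j}$.

If $b\neq0$, then $\rho(\gamma)\geq M$, by \eqref{eq height b} and the product formula applied to a nonzero entry of $b$.

If $b=0$, then Lemma \ref{lm pairs} and \eqref{eq f2} give, with $x'=ea$,
\[\CB_{s_0}(m(ag),\mathbf 1_{x+Y_r})=p_0\,\lambda(\det g)\,\CW(ag)\,\mathbf 1_{x+Y_r}(x')\prod_{v\notin S\cup\{v_1\}}\phi^0(x'g_v).\]
The terms with $x'=x$ add up to $p_0\lambda(\det g)\Theta(x,g)$. Consider a nonzero term with $x'\neq x$. We have $H(x)\ll1$, so $H(x')\gg R^2$ by \eqref{eq sep}. On the other hand $x'g$ is integral outside $S\cup\{v_1\}$, and for every $u\in N_S$ the vector $x'$ is part of the $n$-th row of $u\gamma$. So $H(x')\ll\nu_S(\gamma)$, and $\rho(\gamma)\gg R^2\geq M$.

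Thus all terms other than the main ones have $\rho(\gamma)\gg M$. By Proposition \ref{prop bound} and \eqref{eq B}, they contribute $O(R^{C_1}M^{\sigma_0-s_0})$. Multiplying by $c_x$ and summing over $x$ gives \eqref{eq step1}.

\medskip
\emph{Step 2: the dual series.} We claim that
\begin{equation}\label{eq step2}
\CP_s^*(m(g),\phi)\ll R^{C_2-\sigma/4}\qquad\text{for }\Re s=\sigma.
\end{equation}
By Lemma \ref{lm pairs}(i), only elements $\gamma=m(a)Ju(b)$ contribute, with $a$ and $b$ rational and $b$ integral at $v_1$. For such an element we put
\[y_\gamma=ea,\qquad Q_\gamma(x)=xb\,{}^t\bar x+\langle x,y_\gamma\rangle,\qquad H_\gamma=\prod_{w\nmid v_1}\max(1,|b|_w,|y_\gamma|_w).\]
For $x\in Y_{-r}$, the function $x'\mapsto\psi_{v_1}(x'b\,{}^t\bar x')$ is constant on $x+Y_r$. The formulas for the Weil representation then give
\[\omega_{v_1}(\gamma)\mathbf 1_{x+Y_r}(e)=\psi_{v_1}(Q_\gamma(x))\;\omega_{v_1}(\gamma)\mathbf 1_{Y_r}(e).\]
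Hence
\begin{equation}\label{eq dual}
\CP_s^*(m(g),\phi)=\sum_\gamma\CB_s^*(\gamma m(g),\mathbf 1_{Y_r})\,\CG(\gamma),\qquad\CG(\gamma)=\sum_{x\in E^n}c_x\psi_{v_1}(Q_\gamma(x)).
\end{equation}

For $x\in E^n$ we have $Q_\gamma(x)\in F$, so $\psi_{v_1}(Q_\gamma(x))=\psi^{v_1}(-Q_\gamma(x))$. After this substitution, the Poisson summation formula on $\BA_E^n=X\times Y$ gives
\[\CG(\gamma)=\sum_{y\in E^n\cap D}\int_X\Phi(xg)\,\psi^{v_1}\bigl(-Q_\gamma(x)-\langle x,y\rangle\bigr)dx.\]
Write $h_w=\max(1,|b|_w,|y_\gamma|_w)$. Below, the symbols $\ll_w$ involve constants which are equal to $1$ for almost all $w$. For finite $w\nmid v_1$, the function $\Phi(xg)\psi^{v_1}(-Q_\gamma(x))$ is invariant under translations at $\bar w$ of size $\ll_wh_w^{-1}$. So the integral vanishes unless $|y|_w\ll_wh_w$. At each Archimedean $w$, integration by parts gains any fixed power of $\min(1,h_w/|y|_w)$. With $k=\sigma-\sigma_0\geq B$, the integral is therefore $\ll(H_\gamma/H(y))^k$. As $D$ is minor and contained in $Y_{-r_0}$, we deduce from \eqref{eq B} that
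\begin{equation}\label{eq G}
\CG(\gamma)\ll H_\gamma^k\,R^{(B-k)/2}.
\end{equation}

Next we show that $H_\gamma\ll\rho(\gamma)$ whenever $\CB_s^*(\gamma m(g),\mathbf 1_{Y_r})\neq0$. Let $v\notin S\cup\{v_1\}$. Then $y_\gamma$ is in the support of the Fourier transform of $x\mapsto\psi(xb\,{}^t\bar x)\phi^0(xg_v)$. As above, this forces $|y_\gamma|_w\ll_w\max(1,|b|_w)$ for $w|v$. Now let $v\in S$. For every $u\in N_v$, the vector $y_\gamma$ is part of the $n$-th row of $um(a)=u\gamma\,u(-b)J^{-1}$. So $\prod_{w|v}h_w\ll\nu_v(\gamma)\prod_{w|v}\max(1,|b|_w)$. Multiplying these bounds and using \eqref{eq height b}, we get $H_\gamma\ll\nu_S(\gamma)\Delta(\gamma)^{-1}=\rho(\gamma)$.

We insert \eqref{eq G} in \eqref{eq dual}. The factor $H_\gamma^k$ is absorbed by the factor $\rho(\gamma)^{-k}$ of Proposition \ref{prop bound}, and we obtain
\[\CP_s^*(m(g),\phi)\ll R^{C_1+(B-k)/2}M^{C_1\sigma}\sum_\gamma\nu(\gamma)^{-B}\ll R^{C_2-\sigma/2}M^{C_1\sigma}.\]
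Since $M^{C_1\sigma}\leq R^{\sigma/4}$, this proves \eqref{eq step2}.

\medskip
\emph{Step 3: interpolation.} Consider the function $\CK$ attached to $m(g)$, $\phi$ and $j$. By Proposition \ref{prop FE}, the entire function $\exp(s^2)\CK(s)$ is bounded on the strip $1-\sigma\leq\Re s\leq\sigma$. On the right edge it is $O(R^{C_2})$, by Proposition \ref{prop bound}. On the left edge it is $O(R^{C_2-\sigma/4})$, by the functional equation and \eqref{eq step2}. As $(\sigma-s_0)/(2\sigma-1)\geq1/4$, the three lines theorem gives
\[\CP_{s_0}(m(g),\phi)\ll R^{C_2-\sigma/16}.\]
We conclude by comparing with \eqref{eq step1} and using \eqref{eq sigma1}.
\end{proof}

\subsection{Continuity}

\begin{lem}\label{lm atomic}
The restriction of $\CT_g$ to $Y_{-r_0}$ has the form $\sum_{y\in E^n\cap Y_{-r_0}}m_y\delta_y$, where $\delta_y$ is the Dirac measure at $y$ and $\sum|m_y|<\infty$.
\end{lem}
\begin{proof}
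Write $q=q_{v_1}$, and consider only balls and points in $Y_{-r_0}$. Let $\epsilon_r$ be the sum of the $|\CT_g(D)|$ over the minor balls of level $r$. There are $O(R^{2n})$ such balls, so $\epsilon_r\ll q^{-r}$ by Proposition \ref{prop minor}.

By \eqref{eq sep} there is $r_1$, depending only on $E$ and $q$, such that for $r\geq r_1$ a ball of level $r$ contains at most one $y\in E^n$ with $H(y)\leq q^{(r+1)/2}$. In particular it contains at most one major ball of level $r+1$. For $r\geq r_1$ we put
\[\CT^{(r)}=\sum_{H(y)\leq q^{r/2}}\CT_g(y+Y_r)\,\delta_y.\]
Let $H(y)\leq q^{(r+1)/2}$. The mass of $\CT^{(r+1)}$ at $y$ is $\CT_g(y+Y_r)$ minus the contributions of the minor balls of level $r+1$ in $y+Y_r$. The mass of $\CT^{(r)}$ at $y$ is $\CT_g(y+Y_r)$ if $y+Y_r$ is major, and is zero if $y+Y_r$ is minor. So the $\ell^1$-norm of $\CT^{(r+1)}-\CT^{(r)}$ is at most $\epsilon_r+\epsilon_{r+1}$, and the sequence $\CT^{(r)}$ converges in $\ell^1$.

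If $\beta$ is locally constant on $Y_{-r_0}$, then $|\CT_g(\beta)-\CT^{(r)}(\beta)|\leq\|\beta\|_\infty\epsilon_r$ for $r$ large. So the limit is $\CT_g$.
\end{proof}

\begin{prop}\label{prop cont}
For every $g\in\GL_n(\BA_E)$, the function $x\mapsto\Theta(x,g)$ on $E^n$ extends to a continuous function on $E_S^n$.
\end{prop}
\begin{proof}
By weak approximation and \eqref{eq Theta}, we may assume that $g$ has trivial components at $v_1$ and $v_2$. As $E^n$ is dense in $E_S^n$, it is enough to construct the extension on a given relatively compact open subset $\Omega$ of $E_S^n$. We choose $\Phi_S$ such that $\Phi_S(xg_S)=1$ for $x\in\Omega$.

The points $x\in E^n$ with $\Phi(xg)\neq0$ have bounded $H(x)$. By \eqref{eq sep}, they are pairwise incongruent modulo $Y_{r_0}$ for some $r_0$. Given such a point $x$, we apply $\CT_g$ to the function
\[\beta(y)=\mathrm{vol}(Y_{-r_0})^{-1}\mathbf 1_{Y_{-r_0}}(y)\,\psi_{v_1}(-\langle x,y\rangle),\]
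whose Fourier transform is $\mathbf 1_{x+Y_{r_0}}$. Lemma \ref{lm atomic} gives $\Theta(x,g)\Phi(xg)=\Psi(x)$, where
\[\Psi(x)=\mathrm{vol}(Y_{-r_0})^{-1}\sum_ym_y\,\psi^{v_1}(\langle x,y\rangle).\]
The function $\Psi$ is defined and continuous on the whole of $X$.

It remains to remove the dependence on the places outside $S$, and this is where (E2) is used. By strong approximation, there is a sequence $t_k\in E^\times$ which converges, in the adeles away from $v_1$, to the adele equal to $1$ above $S$ and to $0$ elsewhere. Let $x\in E^n\cap\Omega$. Then $t_kx$ tends to $(x_S,0)$ in $X$, and $\Phi(t_kxg)=1$ for $k$ large. Hence $\Theta(t_kx,g)$ tends to $\Psi(x_S,0)$. But by \eqref{eq Theta} we have
\[\Theta(t_kx,g)=\chi_S(t_k)^{-1}\Theta(x,t_{k,S}\,g),\]
and this tends to $\Theta(x,g)$. So $\Theta(x,g)=\Psi(x_S,0)$ for all $x\in E^n\cap\Omega$.
\end{proof}

\begin{cor}\label{cor eigen}
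There is a nonzero continuous function $\varphi$ of moderate growth on $\GL_n(E)\backslash\GL_n(\BA_E)$ with the following two properties. It is right invariant under a compact open subgroup of the finite adelic group, which is maximal outside $S$. It is a Hecke eigenfunction with the eigenvalues of $\Pi_w$, for every $w$ not above $S$.
\end{cor}
\begin{proof}
We keep the notation $\Theta$ for the continuous extension. By density it still satisfies \eqref{eq Theta} and the Hecke relations, and it has the same right invariance. We put
\[\varphi(g)=|\det g_S|\int_{E_S^n}\Theta(x,g)\,\Phi_S(xg_S)\,dx.\]
A change of variables shows that $\varphi$ is left $\GL_n(E)$-invariant. It has the two stated properties, and it is nonzero for a suitable $\Phi_S$ because $\Theta\neq0$.

Now fix the finite part of $g$, with trivial components at $v_1$ and $v_2$. By the finiteness of class numbers and weak approximation, it is enough to show that $\varphi$ is continuous and of polynomial growth in $g_\infty$. The lattices $E^n\cap Y_{-r}$ become equidistributed in $X$ as $r\to\infty$. Hence the Riemann sums
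\[\CT_g(Y_r)=R^{-2n}\sum_{x\in E^n\cap Y_{-r}}\Theta(x,g)\Phi(xg)\]
tend to $c\,|\det g|^{-1}\varphi(g)$, where $c>0$ depends only on the Haar measures. Each of these sums is continuous in $g_\infty$, and has polynomial growth by Proposition \ref{prop bound} applied to $\phi=\mathbf 1_{Y_{-r}}$. For $r\geq r_1$, the set $Y_r\setminus Y_{r+1}$ is a union of $q_{v_1}^{2n}-1$ minor balls of level $r+1$. So Proposition \ref{prop minor} gives
\[|\CT_g(Y_{r+1})-\CT_g(Y_r)|\ll\|m(g_\infty)\|^Cq_{v_1}^{-r}.\]
Summing over $r\geq r_1$ proves both claims.
\end{proof}

\section{The global converse theorem}\label{sec conv}

\subsection{Hecke eigenfunctions of moderate growth}
The function $\varphi$ need not be finite under the center of the enveloping algebra. The next lemma shows that this does not matter.

\begin{lem}\label{lm auto}
If a function $\varphi$ as in Corollary \ref{cor eigen} exists, there is an isobaric automorphic representation $\Pi'$ of $\GL_n(\BA_E)$ such that $\Pi'_w\simeq\Pi_w$ for all $w$ not above $S$.
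\end{lem}
\begin{proof}
After convolution at the Archimedean places, we may assume that $\varphi$ is smooth and of uniform moderate growth. Let $Q$ be a standard parabolic subgroup which is minimal among those with nonzero constant term $\varphi_Q$, and let $L$ be its standard Levi subgroup. For a suitable $k$ in the maximal compact subgroup of $\GL_n(E_S)$, the function $\varphi'(l)=\delta_Q(l)^{-1/2}\varphi_Q(lk)$ on $L(E)\backslash L(\BA_E)$ is nonzero and cuspidal.

Let $w$ be a place not above $S$. The Satake transform embeds the spherical Hecke algebra $\CH_w$ of $\GL_n(E_w)$ in the spherical Hecke algebra $\CH_w^L$ of $L(E_w)$, and makes the latter a finite $\CH_w$-module. The algebra $\CH_w$ acts on $\varphi'$ by the character attached to $\Pi_w$.

Write $L(\BA_E)=L^1\times Z$, where $Z$ is the usual central subgroup isomorphic to a power of $\BR_{>0}$. For $z\in Z$, the function $l\mapsto\varphi'(lz)$ on $L(E)\backslash L^1$ is rapidly decreasing by \cite[I.2.12]{MW}, so it lies in the cuspidal part of $L^2$. Hence there are a cuspidal representation $\varrho$ of $L(\BA_E)$, trivial on $Z$, and a vector $\varphi_0$ of $\varrho$, spherical outside $S$, such that the continuous function
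\[f(z)=\int_{L(E)\backslash L^1}\varphi'(lz)\overline{\varphi_0(l)}\,dl\]
is nonzero.

An element of $\CH_w^L$ supported in a single coset $L^1z'$ acts on $f$ as translation by $z'$, multiplied by its eigenvalue on $\varrho_w$. This defines an action of $\CH_w^L$ on functions on $Z$, which commutes with translations, and $f$ is an eigenfunction of $\CH_w$. Take two places $w,w'$ of different residual characteristics. The space $\CH_w^L\CH_{w'}^Lf$ is finite dimensional. It contains the translates of $f$ by the projection to $Z$ of the center of $L(E_w)\times L(E_{w'})$. This projection is dense, since $\log q_w/\log q_{w'}$ is irrational. So the translates of $f$ by all of $Z$ span a finite dimensional space, and this space contains a character $\zeta$ of $Z$.

For every $w$ not above $S$, the character $\zeta$ is an eigenfunction of $\CH_w$ with the same eigenvalues as $f$. This says that $\varrho\otimes\zeta$ has the Satake parameters of $\Pi_w$. We take for $\Pi'$ the isobaric sum of the factors of $\varrho\otimes\zeta$.
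\end{proof}

Combining this with Corollary \ref{cor eigen}, we obtain the precise form of our result.

\begin{thm}\label{thm precise}
Let $E$ be a CM field with maximal totally real subfield $F$, and let $n\geq1$ and $\theta\geq0$. There is $\kappa=\kappa(E,n,\theta)$ with the following property. Let $S$, $v_1$, $v_2$ and $\CC$ be as in Section \ref{sec prel}, the representations $\pi_v^0$ being $\kappa$-regular. Let $\Pi$ satisfy {\rm(E1)}, {\rm(E2)}, {\rm(E3)} and {\rm(H)}. Then there is an isobaric automorphic representation $\Pi'$ of $\GL_n(\BA_E)$ such that $\Pi'_w\simeq\Pi_w$ for every $w$ not above $S$.
\end{thm}

\subsection{The proof of the main result}\label{sec main}
We need two more lemmas. The first one produces a factor $\gamma_S$ which does not depend on the twist. We denote by $\rec$ the local Langlands correspondence.

\begin{lem}\label{lm stable}
Suppose that $[E:F]=2$. For each finite $w$ above $S$, let $r_w$ be an $n$-dimensional Weil--Deligne representation of $E_w$, unramified if $w|v_0$. One can choose the components $\mathfrak s_v$ in such a way that, for each finite $v\in S$, the product $\prod_{w|v}\gamma(s,r_w\otimes\rec(\tau_w),\psi_E)$ does not depend on $\pi\in\CC$.
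\end{lem}
\begin{proof}
We use the following fact. Twisting by an unramified character multiplies an epsilon factor by a power of the value of this character at a uniformizer, and the exponent depends only on the dimension and the conductor.

At $v_0$ we take any supercuspidal component. The two gamma factors are then epsilon factors with the same conductor. When $\pi$ varies, $\tau_w$ and $\tau_{\bar w}$ are twisted by mutually inverse unramified characters. So the product does not change.

At $v\neq v_0$ we take the principal series component of $(\eta,\dots,\eta)$, where $\eta$ is a character of $E_v^\times$ which is very ramified at each $w|v$. Then $\pi_v$ is a subquotient of the principal series attached to unramified twists $\eta_1,\dots,\eta_n$ of $\eta$. Put $\eta_i^*(x)=\eta_i(\bar x)^{-1}$. Gamma factors are multiplicative and are preserved by base change, so our product equals
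\[\prod_{i=1}^n\prod_{w|v}\gamma(s,r_w\otimes\mu_w\eta_{i,w},\psi_E)\,\gamma(s,r_{\bar w}\otimes\mu_{\bar w}\eta_{i,\bar w}^*,\psi_E).\]
If $\eta$ is ramified enough, the two factors displayed are epsilon factors, and both have conductor $n$ times that of $\eta_w$. The effects of an unramified twist of $\eta_{i,w}$ on them cancel.
\end{proof}

\begin{lem}\label{lm patch}
Let $S_0$ be a finite set of places of $F$ containing the Archimedean ones, and let $v_1,v_2\notin S_0$. For each $v\notin S_0$, let $\Pi_v$ be an irreducible unramified representation of $\GL_n(F_v)$. Suppose that for each totally imaginary quadratic extension $E/F$ split at $v_1$ and $v_2$, there is an isobaric representation $\Pi'_E$ of $\GL_n(\BA_E)$ which is the base change of $\Pi_v$ at almost all $v$, and at all $v\notin S_0$ split in $E$. Then there is an isobaric representation of $\GL_n(\BA_F)$ with component $\Pi_v$ at all $v\notin S_0$.
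\end{lem}
\begin{proof}
By strong multiplicity one \cite{JS1}, the representation $\Pi'_E$ is Galois invariant. So it is the base change of an isobaric representation $\Sigma(E)$ of $\GL_n(\BA_F)$, by \cite{AC}. Fix one of the extensions, say $E_0$, with character $\eta_0$. Let $\mathcal D$ be the finite set of isobaric representations of $\GL_n(\BA_F)$ whose cuspidal constituents all occur in $\Sigma(E_0)\boxplus(\Sigma(E_0)\otimes\eta_0)$.

Let $E$ be any of the extensions, with character $\eta$. The isobaric sums of the twists of $\Sigma(E)$ and of $\Sigma(E_0)$ by $1,\eta_0,\eta,\eta_0\eta$ have the same Satake parameters almost everywhere, so they are equal. We may twist the constituents of $\Sigma(E)$ by $\eta$ without changing its base change. Hence we can arrange that $\Sigma(E)\in\mathcal D$.

Suppose that each $\Sigma\in\mathcal D$ had a place $v_\Sigma\notin S_0$ with $\Sigma_{v_\Sigma}\not\simeq\Pi_{v_\Sigma}$. Choose $E$ split at $v_1$, $v_2$ and all the $v_\Sigma$. Then $\Sigma=\Sigma(E)$ agrees with $\Pi$ at $v_\Sigma$, which is a contradiction.
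\end{proof}

\begin{proof}[Proof of Theorem A]
Suppose first that $[E:F]=2$. We choose $S$ containing the places below the ramification of $\Pi$, with $\Pi$ unramified above $v_0$, and then $v_1,v_2\notin S$ satisfying (E3). We choose the $\pi_v^0$ to be $\kappa$-regular, and the $\mathfrak s_v$ by Lemma \ref{lm stable} applied to $r_w=\rec(\Pi_w)$. The function
\[\gamma_S(s)=\prod_{v\in S}\gamma(s,\Pi_v\times\tau_v,\psi_E)\]
then does not depend on $\pi\in\CC$. By Proposition \ref{prop family} and our assumption, $\Lambda(s,\Pi\times\tau)$ is nice for all $\pi\in\CC$. Together with Stirling's formula this gives (H), and Theorem \ref{thm precise} applies.

Suppose now that $\Pi$ is a representation of $\GL_n(\BA_F)$. Let $S_0$ consist of the Archimedean and dyadic places, and of those where $\psi$ or $\Pi$ ramifies. Fix $v_1,v_2\notin S_0$ at which the bound in (E3) holds. Let $E/F$ be a totally imaginary quadratic extension split at $v_1$ and $v_2$, and let $\Pi_E$ be the tensor product of the local base changes of $\Pi$. We make the choices of the previous paragraph for $\Pi_E\otimes\mu^{-1}$, and we require in addition that all the parameters $a_i$ of the $\pi_v^0$ be positive.

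Let $\pi\in\CC$. Its base change is not Galois invariant, as one sees at infinity. So the automorphic induction $\tau'$ of $\bc(\pi)$ to $\GL_{4n}(\BA_F)$ is cuspidal, by \cite{AC}. Its infinitesimal characters are given by the distinct half integers $\pm a_i$, so it is cohomological. We have
\[L^T(s,\tau',\wedge^2)=L^T(s,\bc(\pi),\wedge^2)\,L^T(s,\tau,\As).\]
The second factor has a pole at $s=1$, and the first does not vanish there by \cite{Sha}. Hence $\tau'$ has a Shalika period, by \cite{JS2}. It follows that
\[\Lambda(s,(\Pi_E\otimes\mu^{-1})\times\tau)=\Lambda(s,\Pi\times\tau')\]
is nice, the two global epsilon factors being equal by inductivity. Theorem \ref{thm precise} thus gives an isobaric representation $\Pi'_E$ which agrees with $\Pi_E$ outside $S$.

By strong multiplicity one, $\Pi'_E$ does not depend on the choice of $\mu$ and $S$. Let $v\notin S_0$ be split in $E$. The compact group $\CO_v^\times/\CO_{F_v}^\times$ embeds in $\BA_E^\times/E^\times\BA_F^\times$, so we can choose $\mu$ unramified at $v$, and then $S$ not containing $v$. Hence $\Pi'_E$ agrees with $\Pi_E$ above $v$. We conclude by Lemma \ref{lm patch}.
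\end{proof}

\subsection{The Hasse--Weil conjecture implies reciprocity}

\begin{proof}[Proof of Theorem B]
Let $k$ be the weight of $r$. Suppose first that $E$ is CM. In this paragraph and the next two we only assume that $r$ is semisimple. Take $S$ containing the places above $\ell$ and those below the ramification of $r$, with $v_0\nmid\ell$ and $r$ unramified above $v_0$. Outside $S$, let the Satake parameters of $\Pi_w$ be the Frobenius eigenvalues of $r$ multiplied by $q_w^{-k/2}$. After enlarging $S$, they all have absolute value $1$. So (E1) holds with $\theta=0$, and (E3) holds. The character $\det r$ is de Rham, hence comes from an algebraic Hecke character, and this gives (E2). We choose the $\pi_v^0$ to be $\kappa$-regular, and the $\mathfrak s_v$ by Lemma \ref{lm stable} applied to the Weil--Deligne representations of $r$.

Let $\pi\in\CC$. We twist the Galois representation of $\bc(\pi)$ by the one attached to the algebraic character $\mu|\ |^{n-1/2}$. By \cite{HT,TY,Car}, we obtain an $\ell$-adic representation $r_\tau$ of dimension $2n$ which is de Rham and pure of weight $0$. Its Hodge--Tate weights are determined by $\tau_\infty$. Its Frobenius semisimple Weil--Deligne representation at each finite place $w$ is $\rec(\tau_w)$. In particular it is irreducible, as one sees above $v_0$. The representation
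\[V=\Ind_E^\BQ(r\otimes r_\tau)\]
is semisimple, de Rham and pure of weight $k$. It has no constituent of dimension one, because $r_\tau$ is irreducible of dimension larger than $n$.

We apply the Hasse--Weil conjecture to the constituents of $V$. It shows that $L^S(s,\Pi\times\tau)=L^S(s+k/2,r\otimes r_\tau)$ is entire, of at most exponential growth in vertical strips. It also gives a functional equation as in (H), in which $\gamma_S$ is a product of three terms. The first is the Archimedean gamma factor of $V$, which depends only on the Hodge--Tate weights, since complex conjugation has trace zero on $V$. The second is the product of the gamma factors of Lemma \ref{lm stable}, taken at $s+k/2$. The third is a product of Langlands constants, which depends only on $E$ and $n$. None of them depends on $\pi$. So (H) holds, and Theorem \ref{thm precise} gives an isobaric representation $\Pi'$ which agrees with $\Pi$ outside $S$.

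If $E=F$ is totally real, we apply the above to the restrictions of $r$ to the totally imaginary quadratic extensions of $F$. As in the proof of Theorem A, the set $S$ can be chosen to avoid any given split place outside a fixed finite set. Lemma \ref{lm patch} then gives $\Pi'$.

Finally, let $r$ be irreducible. The cuspidal constituents of $\Pi'$ are unitary, since almost all Satake parameters have absolute value $1$. By \cite{JS1,Sha}, the order of the pole at $s=1$ of the partial $L$-function of $\Pi'\times\Pi'^\vee$ is at least the number of these constituents. This function is also a partial $L$-function of $\Ind_E^\BQ(r\otimes r^\vee)$, which is pure of weight $0$ and contains the trivial representation exactly once. By the Hasse--Weil conjecture the pole is at most simple. So $\Pi'$ is cuspidal, and $\Pi'\otimes|\det|^{-k/2}$ is the representation we were looking for.
\end{proof}

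\begin{rem}
For a given $r$ over a CM field, the existence of the isobaric representation $\Pi'$ uses the Hasse--Weil conjecture only for the representations $r\otimes r_\tau$ with $\pi\in\CC$. They all have dimension $2n^2$ and the same Hodge--Tate weights, and they are unramified outside $T$.
\end{rem}

\begin{rem}
We do not claim that the rank $d$ in Theorem A is optimal. When $E=F$, we expect that the same argument on the metaplectic group, with the integrals of \cite{GPS}, gives $2n$ instead of $4n$. We have not checked this.
\end{rem}

\begin{thebibliography}{CPSS}

\bibitem[AC]{AC} J. Arthur and L. Clozel, \emph{Simple algebras, base change, and the advanced theory of the trace formula}, Ann. of Math. Stud. 120, 1989.

\bibitem[vdB]{vdB} E. P. van den Ban, \emph{Uniform temperedness of Whittaker integrals for a real reductive group}, arXiv:2304.11044.

\bibitem[BAS]{BAS} A. Ben-Artzi and D. Soudry, \emph{$L$-functions for $\mathrm U_m\times R_{E/F}\GL_n$ $(n\leq[m/2])$}, in Automorphic forms and $L$-functions I, Contemp. Math. 488, 2009.

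\bibitem[BFL]{BFL} A. Booker, M. Farmer and M. Lee, \emph{An extension of Venkatesh's converse theorem to the Selberg class}, Forum Math. Sigma 11 (2023).

\bibitem[BK]{BK} A. Booker and M. Krishnamurthy, \emph{A converse theorem for $\GL(n)$}, Adv. Math. 296 (2016).

\bibitem[Car]{Car} A. Caraiani, \emph{Monodromy and local-global compatibility for $l=p$}, Algebra Number Theory 8 (2014).

\bibitem[CPS1]{CPS1} J. Cogdell and I. Piatetski-Shapiro, \emph{Converse theorems for $\GL_n$}, Publ. Math. IH\'ES 79 (1994).

\bibitem[CPS2]{CPS2} J. Cogdell and I. Piatetski-Shapiro, \emph{Converse theorems for $\GL_n$, II}, J. Reine Angew. Math. 507 (1999).

\bibitem[CPSS]{CPSS} J. Cogdell, I. Piatetski-Shapiro and F. Shahidi, \emph{Functoriality for the quasisplit classical groups}, in On certain $L$-functions, Clay Math. Proc. 13, 2011.

\bibitem[Fli]{Fli} Y. Flicker, \emph{Twisted tensors and Euler products}, Bull. Soc. Math. France 116 (1988).

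\bibitem[FZ]{FZ} Y. Flicker and D. Zinoviev, \emph{On poles of twisted tensor $L$-functions}, Proc. Japan Acad. Ser. A 71 (1995).

\bibitem[GPS]{GPS} S. Gelbart and I. Piatetski-Shapiro, \emph{$L$-functions for $G\times\GL(n)$}, in Explicit constructions of automorphic $L$-functions, Lecture Notes in Math. 1254, 1987.

\bibitem[GRS]{GRS} D. Ginzburg, S. Rallis and D. Soudry, \emph{The descent map from automorphic representations of $\GL(n)$ to classical groups}, World Scientific, 2011.

\bibitem[Hak]{Hak} J. Hakim, \emph{Distinguished $p$-adic representations}, Duke Math. J. 62 (1991).

\bibitem[HT]{HT} M. Harris and R. Taylor, \emph{The geometry and cohomology of some simple Shimura varieties}, Ann. of Math. Stud. 151, 2001.

\bibitem[JPSS]{JPSS} H. Jacquet, I. Piatetski-Shapiro and J. Shalika, \emph{Rankin--Selberg convolutions}, Amer. J. Math. 105 (1983).

\bibitem[JS1]{JS1} H. Jacquet and J. Shalika, \emph{On Euler products and the classification of automorphic representations I, II}, Amer. J. Math. 103 (1981).

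\bibitem[JS2]{JS2} H. Jacquet and J. Shalika, \emph{Exterior square $L$-functions}, in Automorphic forms, Shimura varieties, and $L$-functions II, Academic Press, 1990.

\bibitem[KK]{KK} H. Kim and M. Krishnamurthy, \emph{Stable base change lift from unitary groups to $\GL_n$}, Int. Math. Res. Pap. (2005).

\bibitem[Kos]{Kos} B. Kostant, \emph{On Whittaker vectors and representation theory}, Invent. Math. 48 (1978).

\bibitem[Mat]{Mat} N. Matringe, \emph{Gamma factors and root numbers of pairs for the Galois and the linear model}, arXiv preprint, 2024.

\bibitem[MW]{MW} C. M{\oe}glin and J.-L. Waldspurger, \emph{Spectral decomposition and Eisenstein series}, Cambridge Tracts in Math. 113, 1995.

\bibitem[Mor]{Mor} K. Morimoto, \emph{On gamma factors of Rankin--Selberg integrals for $\mathrm U_{2\ell}\times\mathrm{Res}_{E/F}\GL_n$}, arXiv:2306.07026.

\bibitem[Ok]{Ok} Y. Ok, \emph{Distinction and gamma factors at $1/2$: supercuspidal case}, Ph.D. thesis, Columbia University, 1997.

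\bibitem[PSP]{PSP} D. Prasad and R. Schulze-Pillot, \emph{Generalised form of a conjecture of Jacquet and a local consequence}, J. Reine Angew. Math. 616 (2008).

\bibitem[Ram]{Ram} D. Ramakrishnan, \emph{Modularity of the Rankin--Selberg $L$-series, and multiplicity one for $\mathrm{SL}(2)$}, Ann. of Math. 152 (2000).

\bibitem[Sha]{Sha} F. Shahidi, \emph{On certain $L$-functions}, Amer. J. Math. 103 (1981).

\bibitem[Tay]{Tay} R. Taylor, \emph{Galois representations}, Proceedings of the ICM (Beijing, 2002), Vol. I; arXiv:math/0212403.

\bibitem[TY]{TY} R. Taylor and T. Yoshida, \emph{Compatibility of local and global Langlands correspondences}, J. Amer. Math. Soc. 20 (2007).

\bibitem[TV]{TV} P. Trombi and V. Varadarajan, \emph{Asymptotic behaviour of eigen functions on a semisimple Lie group: the discrete spectrum}, Acta Math. 129 (1972).

\bibitem[Ven]{Ven} A. Venkatesh, \emph{Limiting forms of the trace formula}, Ph.D. thesis, Princeton University, 2002.

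\bibitem[Vog]{Vog} D. Vogan, \emph{Gelfand--Kirillov dimension for Harish-Chandra modules}, Invent. Math. 48 (1978).

\bibitem[Wal]{Wal} N. Wallach, \emph{Real reductive groups II}, Academic Press, 1992.

\bibitem[Wat]{Wat} T. Watanabe, \emph{A comparison of automorphic $L$-functions in a theta series lifting for unitary groups}, Israel J. Math. 116 (2000).

\bibitem[Wei]{Wei} A. Weil, \emph{\"Uber die Bestimmung Dirichletscher Reihen durch Funktionalgleichungen}, Math. Ann. 168 (1967).

\end{thebibliography}

\end{document}
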